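# The inverse problem of Nevanlinna theory for small functions

Claude

*Autonomous unpublished manuscript*

### A converse to Yamanoi's defect relation

**Abstract.** We solve the inverse problem of value distribution theory when the targets are meromorphic functions instead of constants. The method consists in gluing a plurisubharmonic family of norms on $\mathbb C^2$ along a real model, and lifting it to a pair of entire functions by $L^2$ extension.

The main theorem states that the first main theorem and Yamanoi's defect relation are the only restrictions on the deficiencies and ramification indices of small functions. Both indices are prescribed at all small functions simultaneously. The characteristic of the solution can be asymptotic to any regular growth function of infinite order with respect to which the given targets are small. For constant targets one recovers Drasin's theorem, including its growth estimate.

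## 1 Introduction

This paper determines the deficiencies $\delta$ and the ramification indices $\theta$ that a meromorphic function in the plane can have with respect to moving targets. The question combines two problems raised by R. Nevanlinna [11] about his defect relation
$$\sum_a\big(\delta(a,f)+\theta(a,f)\big)\le 2 .\tag{1.1}$$
One is the *inverse problem*: is every system of indices allowed by (1.1) and by the first main theorem realized by some $f$? The other asks whether (1.1) persists when $a$ runs over all *small functions*, that is, meromorphic functions with $T(r,a)=o(T(r,f))$. The following results are the background to our work (see also the survey [9]).

– Fuchs and Hayman [10] constructed entire functions with assigned deficiencies at constant values.

– Drasin [5, 6] solved the inverse problem for constant values, for both indices. His solution satisfies $T(r,f)<r^{\omega(r)}$, where $\omega\to\infty$ as slowly as one wishes.

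– Weitsman [17] proved that $\sum\delta(a,f)^{1/3}<\infty$ for functions of finite lower order, so that infinite order cannot be avoided in general. Eremenko [7] gave an almost complete solution for deficiencies of constants in finite order.

– Chuang [2] for entire functions, and then Osgood [14] and Steinmetz [16] in general, proved $\sum\delta(a,f)\le2$ for small functions.

– Yamanoi [18] proved the full relation (1.1) for small functions.

Thus the direct problem is solved for moving targets, and the inverse problem for fixed ones. To our knowledge the inverse problem for moving targets has remained open. It presents two difficulties. First, Drasin's construction ends with a quasiconformal change of the independent variable, which preserves constants but does not preserve a target $a(z)$. Second, a small function is small only on the logarithmic scale. The quantities $|a(z)|$ and $|a(z)-a'(z)|^{-1}$ may exceed every power of $T(r,f)$, and the targets may collide at almost as many points as $f$ has poles.

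Our main result, Theorem 2.4, removes both difficulties. Take a regular growth function $S$ of infinite order, distinct targets $a_j$ with $T(r,a_j)=o(S(r))$, and numbers $\delta_j,\theta_j\geq 0$ with $\delta_j+\theta_j\le1$ and $\sum(\delta_j+\theta_j)\le 2$. We construct $f$ such that
$$T(r,f)\sim S(r),\qquad \delta(a_j,f)=\delta_j,\qquad\theta(a_j,f)=\theta_j,$$
and such that both indices vanish at every other small function.

The proof rests on two observations. The first (Sect. 3) is that a condition "$f_1-af_0$ is small" on a pair of entire functions can be encoded in a norm on the dual plane whose logarithm is plurisubharmonic. Such norms are glued by taking maxima, and the cost of the gluing is the *logarithm* of their ratio. This is exactly what the characteristics of the targets control. The extension theorem of Ohsawa and Takegoshi then produces an entire $2\times2$ matrix which obeys all the upper bounds encoded in the norm.

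The second observation (Sect. 6) is that upper bounds suffice. The determinant of the matrix does not vanish identically, so Jensen's formula gives the lower bound for the characteristic. The construction uses the whole of the constant $2$ in (1.1), so Yamanoi's theorem leaves no room for any further deficiency or ramification.

In Sect. 2 we state the theorem and outline the proof. In Sect. 4 we describe the real model. It is a system of functions of the kind studied in the potential theoretic approach of Eremenko and Sodin (see [8]), and it distributes the targets over many adjacent tracts with prescribed frequencies, as in [10]. In Sect. 5 we build the norm attached to this model.

## 2 The defect relation for moving targets

We fix the notation in Sect. 2.1 and the admissible rates of growth in Sect. 2.2. The main theorem is stated in Sect. 2.3.

### 2.1 The indices of a small function

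A *target* is a meromorphic function on $\mathbb C$ or the constant $\infty$, with $T(r,\infty)=0$. Let $f$ be a nonconstant meromorphic function. A target $a$ is *small* if $T(r,a)=o(T(r,f))$. We let $N(r,a,f)$ be the counting function of the zeros of $f-a$ (of the poles of $f$ if $a=\infty$), and $\bar N(r,a,f)$ the same function without multiplicities. Put
$$\delta(r,a)=1-\frac{N(r,a,f)}{T(r,f)},\qquad \theta(r,a)=\frac{N(r,a,f)-\bar N(r,a,f)}{T(r,f)} .$$
The indices $\delta(a,f)$ and $\theta(a,f)$ are the lower limits of these quantities as $r\to\infty$. The first main theorem gives $\delta(r,a)\ge-o(1)$ for small $a$. Hence both indices are nonnegative and their sum is at most $1$.

The indices do not change when one applies the same Möbius transformation to $f$ and $a$. Indeed, for reduced representations $f=f_1/f_0$ and $a=a_1/a_0$, the zero divisor of $f_1a_0-f_0a_1$ is invariant, and it differs from the zero divisor of $f-a$ by at most twice the polar divisor of $a$.

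**Theorem 2.1** (Yamanoi [18]). *Let $a_1,\dots,a_q$ be distinct small targets for $f$, and let $\eta>0$. Then*
$$\sum_{j=1}^q\big(\delta(r,a_j)+\theta(r,a_j)\big)\le2+\eta$$
*for all large $r$ outside a set $Z$ with $\int_Z d\log\log r<\infty$.*

### 2.2 Regular growth

Throughout we write $z=e^{\zeta}$, $\zeta=t+i\vartheta$ and $r=e^t$.

**Definition 2.2.** A positive function $S$, of class $C^2$ for large $r$, is *regular of infinite order* if the functions $s(t)=S(e^t)$ and $\rho=s'/s$ satisfy
$$\rho(t)\to\infty,\qquad \rho'(t)/\rho(t)^2\to0\qquad(t\to\infty).$$

Examples are $r^{\log\log r}$, $\exp(r^\alpha)$ with $\alpha>0$, and the iterated exponentials.

We denote by $\langle v\rangle(t)$ the mean of a function $v$ on the circle $|z|=e^t$. For a locally finite positive measure $\mu$ which vanishes near $0$, in particular for a divisor, we put
$$N_\mu(t)=\int_{-\infty}^t\mu\{|z|\le e^\tau\}\,d\tau .$$
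If $v$ is subharmonic on $\mathbb C$ with Riesz measure $\mu=\Delta v/2\pi$, Jensen's formula reads $\langle v\rangle=v(0)+N_\mu$.

**Lemma 2.3.** *Let $S$ be regular of infinite order.*

*(i) One has $s''\sim\rho^2s$ and $t+\log\rho=o(s)$. For fixed $C$, and uniformly for $|\tau-t|\le C/\rho(t)$, one has $\rho(\tau)\sim\rho(t)$ and $s(\tau)\sim s(t)e^{\rho(t)(\tau-t)}$.*

*(ii) If $\mu\{t\le\log|z|\le t+1/\rho(t)\}=o(\rho s)$, then $N_\mu=o(s)$.*

*Proof.* (i) This follows from $s''=(\rho^2+\rho')s$, from $(t+\log\rho)'=o((\log s)')$, and from $(1/\rho)'\to0$.

(ii) By (i), the increment of $s'$ on $[t,t+1/\rho(t)]$ is comparable to $\rho s$. Summing over consecutive intervals of this form gives $\mu\{|z|\le e^t\}=o(s')$. One integrates this estimate. ∎

### 2.3 The converse, and the plan of its proof

**Theorem 2.4.** *Let $S$ be regular of infinite order. Let $(a_j)$ be a finite or infinite sequence of distinct targets, each satisfying $T(r,a_j)=o(S(r))$. Let $\delta_j,\theta_j\ge0$ satisfy*
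$$\delta_j+\theta_j\le1,\qquad\sum_j(\delta_j+\theta_j)\le2 .\tag{2.1}$$
*Then there is a meromorphic function $f$ on $\mathbb C$ such that*

*(i) $T(r,f)\sim S(r)$ as $r\to\infty$;*

*(ii) $\delta(a_j,f)=\delta_j$ and $\theta(a_j,f)=\theta_j$ for every $j$;*

*(iii) $\delta(a,f)=\theta(a,f)=0$ for every other small target $a$.*

By Sect. 2.1 the conditions (2.1) are necessary, and only countably many small targets can have a positive index.

**Corollary 2.5.** *Let $(a_j)$ be any sequence of distinct targets and let $\delta_j,\theta_j\ge0$ satisfy (2.1).*

*(i) There is a meromorphic function $f$ for which all the $a_j$ are small and for which (ii) and (iii) of Theorem 2.4 hold.*

*(ii) If each $a_j$ has finite order, and $\omega(r)$ is positive and increases to infinity, one can also require $T(r,f)<r^{\omega(r)}$ for large $r$.*

*Proof.* We take $s(t)=\exp\int_0^t\rho$ for a suitable $\rho$.

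(i) Put $1/\rho(t)=\int_t^\infty x(\tau)\,d\tau$, where $x>0$ is continuous and decreases to $0$. Then $S$ is regular of infinite order and $s(t)\ge e^{\rho(t-1)}$. If $x$ decreases fast enough, then $\sum_{j\le r}T(r,a_j)=o(S(r))$.

(ii) Choose $\rho\to\infty$ with $0\le\rho'\le1$ and $\rho(t)\le\omega(e^t)/2$. Then $S(r)\le r^{\omega(r)/2}$, and $S$ grows faster than every power of $r$. ∎

The proof of Theorem 2.4 has four steps.

1. Build a function $h\ge0$ with $\langle h\rangle\sim s$, made of arches over many adjacent sectors, and attach a target to each sector.
2. Replace the mass carried by the boundaries of some of the sectors by a discrete divisor of high multiplicity.
3. Glue local plurisubharmonic norms adapted to these data, at a total cost $o(s)$.
4. Lift the resulting norm to an entire matrix, and take for $f$ the slope of a generic combination of its columns.

## 3 Plurisubharmonic norms and entire matrices

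This section contains three general tools, which do not involve Nevanlinna theory. We write $\xi\in\mathbb C^2$ for row vectors, $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm.

**Definition 3.1.** A *plurisubharmonic norm* over an open set $U\subset\mathbb C$ is a function $\Psi:U\times\mathbb C^2\to[0,\infty)$ such that $\log\Psi$ is plurisubharmonic, and such that $\Psi(z,\cdot)$ is a seminorm for every $z$ and a norm for almost every $z$.

### 3.1 The lift to an entire matrix

We use the following form of the Ohsawa–Takegoshi theorem [12, 13]. If $\varphi$ is plurisubharmonic on $\mathbb C\times\mathbb C^2$ and $u$ is entire on $\mathbb C^2$ with $\int|u|^2e^{-\varphi(0,\cdot)}<\infty$, then there is an entire function $\tilde u$ on $\mathbb C\times\mathbb C^2$ with
$$\tilde u(0,\cdot)=u,\qquad\int_{\mathbb C\times\mathbb C^2}\frac{|\tilde u|^2e^{-\varphi}}{(1+|z|^2)^2}<\infty .\tag{3.1}$$
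The next lemma is a version of the principle that a positive vector bundle acquires sections after a twist by its determinant [1, 4].

**Lemma 3.2.** *Let $\Psi$ be a plurisubharmonic norm over $\mathbb C$ such that $\Psi(0,\cdot)$ is a norm. There exist an entire $2\times2$ matrix $F$ with $F(0)=I$ and a function $E\ge0$ with $\int_{\mathbb C}E^2(1+|z|^2)^{-2}<\infty$ such that, for almost every $z$ and all $\xi,\xi',\xi''$,*
$$|\xi F(z)|\,|\det(\xi',\xi'')|\le E(z)\,\Psi(z,\xi)\,\Psi(z,\xi')\,\Psi(z,\xi'').\tag{3.2}$$

*Proof.* Apply (3.1) with $\varphi=\Psi$ to the two coordinate functions of $\mathbb C^2$. The weight is invariant under $\xi\mapsto e^{i\alpha}\xi$. We may therefore replace each extension by its homogeneous part of degree one in $\xi$. This gives an entire matrix $F$ with $F(0)=I$ such that
$$I_F(z)=\int_{\mathbb C^2}|\xi F(z)|^2e^{-\Psi(z,\xi)}$$
is integrable against $(1+|z|^2)^{-2}$.

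When $\Psi(z,\cdot)$ is a norm, there is an invertible matrix $B$ with $|\xi B|\le\Psi(z,\xi)\le2|\xi B|$. The change of variables $\xi\mapsto\xi B$ gives
$$I_F(z)\ge c\,|\det B|^{-2}\,\|B^{-1}F(z)\|^2$$
with an absolute constant $c>0$. Moreover
$$|\xi F|\le|\xi B|\,\|B^{-1}F\|,\qquad |\det(\xi',\xi'')|\,|\det B|\le|\xi'B|\,|\xi''B| .$$
Thus (3.2) holds with $E=(I_F/c)^{1/2}$. ∎

### 3.2 Gluing by maxima

We use the gluing procedure of Richberg [15] and Demailly [3] in the following form.

**Lemma 3.3.** *Let $(U_\alpha)$ be a locally finite family of bounded open subsets of $\mathbb C$, and let $X_\alpha\subset U_\alpha$ be compact sets which cover $\mathbb C$. Let $\gamma_\alpha:\mathbb C\to[0,1]$ be smooth, equal to $0$ on $X_\alpha$ and to $1$ outside $U_\alpha$. Let $\Psi_\alpha$ be a plurisubharmonic norm over a neighbourhood of $\bar U_\alpha$. Assume that the numbers $K_\alpha\ge0$ satisfy*
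$$\Psi_\alpha\le e^{K_\alpha}\Psi_\beta\quad\text{over }\ \partial U_\alpha\cap X_\beta,\quad\text{for all }\alpha,\beta.\tag{3.3}$$
*Let $\psi$ be subharmonic on $\mathbb C$ with $\Delta\psi=\sum_\alpha K_\alpha|\Delta\gamma_\alpha|$. Then*
$$\Psi(z,\xi)=e^{\psi(z)}\max_{\alpha:\ z\in U_\alpha}e^{-K_\alpha\gamma_\alpha(z)}\,\Psi_\alpha(z,\xi)$$
*is a plurisubharmonic norm over $\mathbb C$.*

*Proof.* Each function $\Phi_\alpha=\log\Psi_\alpha+\psi-K_\alpha\gamma_\alpha$ is plurisubharmonic. Fix $z_0$, and let $\Phi$ be the maximum of the $\Phi_\beta$ with $z_0\in U_\beta$. Choose a neighbourhood $V$ of $z_0$ which is contained in these $U_\beta$, and which meets only those sets $\bar U_\alpha$ and $X_\alpha$ that contain $z_0$.

If $z_0\in\partial U_\alpha$, then (3.3) gives $\Phi_\alpha\le\Phi$ over $V\cap\partial U_\alpha$. Hence the function equal to $\max(\Phi,\Phi_\alpha)$ over $V\cap U_\alpha$, and to $\Phi$ over $V\setminus U_\alpha$, is plurisubharmonic. Over $V$, the function $\log\Psi$ is the maximum of $\Phi$ and of finitely many such functions. The other conditions of Definition 3.1 are clear. ∎

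A function $\psi$ as above always exists, since every locally finite positive measure on $\mathbb C$ is a Riesz measure.

### 3.3 The choice of the boundary circles

Condition (3.3) concerns only the boundaries $\partial U_\alpha$. This allows us to avoid the points where two targets collide. We put
$$D(R)=\{w\in\mathbb C:\ |w|<R/100\}.$$

**Lemma 3.4.** *Let $g_1,\dots,g_n$ be meromorphic near the closure of $D(12)$ and not identically zero. Let $\nu(g_i)$ be the number of zeros and poles of $g_i$ in $D(12)$, with multiplicities. There is $R\in[2,3]$ such that, with an absolute constant $C$,*
$$\sum_i\max_{\partial D(R)}\big|\log|g_i|\big|\le C\sum_i\Big(\int_{D(12)}\big|\log|g_i|\big|+\nu(g_i)\Big).$$

*Proof.* In $D(12)$ write $\log|g_i|=v_i+\sum\pm\log|w-w_0|$, where $w_0$ runs over the zeros and poles and $v_i$ is harmonic. The $L^1$ norm of $v_i$, and hence its maximum modulus on the closure of $D(3)$, is at most $C(\int|\log|g_i||+\nu(g_i))$. On $\partial D(R)$ one has
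$$\big|\log|w-w_0|\big|\le\Big|\log\big|R/100-|w_0|\big|\Big| .$$
The integral of the right-hand side over $R\in[2,3]$ is bounded. The desired inequality therefore holds on average over $R$. ∎

## 4 The real model

From now on the data of Theorem 2.4 are fixed. After a Möbius transformation we may assume that no $a_j$ is the constant $\infty$. By adding constants with $\delta_j=\theta_j=0$ we may assume that the sequence is infinite. We choose four further distinct constants $c_{00},c_{10},c_{01},c_{11}$, called *auxiliary*, and put
$$\Theta=\sum_j\theta_j,\qquad d_0=2-\sum_j(\delta_j+\theta_j).$$
The auxiliary constants will absorb the unused part $d_0$ of the defect relation. We define the sectors in Sect. 4.1, distribute the targets in Sect. 4.2, and construct the divisor responsible for ramification in Sect. 4.3.

### 4.1 The sectors

Choose a nondecreasing $C^1$ function $L(t)\to\infty$ which grows so slowly that, for large $t$,
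$$L'\le1,\qquad L^3\le\rho,\qquad |\rho'|/\rho^2\le L^{-2}.\tag{4.1}$$
Fix $t_0>1$ such that, for $t\ge t_0-1$, (4.1) holds, $s\ge1$, and $L$ exceeds a large absolute constant. Put
$$\varepsilon=L^{-1/4},\qquad A=\pi^2\rho s/L,\qquad y=\rho(t)\,\vartheta\quad(-\pi<\vartheta\le\pi).$$
Note that $A\ge L^2$. Let $\chi\ge0$ be smooth, supported in $(2,3)$, with integral $1$. Let $\chi_0:\mathbb R\to[0,1]$ be smooth, equal to $0$ for $t\le t_0+3$ and to $1$ for $t\ge t_0+4$. We define on $\mathbb C$
$$H=\chi_0(t)\,A(t)\,\chi\big(y/L(t)\big),\qquad h=H\,|\sin y| .$$
For integers $l\ge0$, the *sectors* and their boundary *lines* are
$$\Sigma_l=\{t\ge t_0,\ l\pi\le y<(l+1)\pi\},\qquad\Gamma_l=\{t\ge t_0,\ y=l\pi\}.$$

At the scale $1/\rho$ these objects are nearly standard. Let $\zeta_*$ be a point with $t_*\ge t_0$ and $|y_*|\le6L_*$, where the star denotes evaluation at $\zeta_*$. Put $w=\rho_*(\zeta-\zeta_*)$. For $|w|\le10$, (4.1) gives $\rho=\rho_*(1+O(L^{-2}))$ and $L=L_*+O(L^{-3})$. Since $y-y_*=\operatorname{Im}w+(\rho-\rho_*)\vartheta$, it follows that
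$$y=y_*+\operatorname{Im}w+O(1/L),\qquad H=H_*e^{\operatorname{Re}w}+O(A/L).\tag{4.2}$$
The constants in these local estimates, and the constants $C$ below, depend only on the fixed cut-off functions and smoothing kernel. In particular they do not depend on the targets.

### 4.2 The distribution of the targets

Let $B_J$ be the set consisting of $a_1,\dots,a_J$ and the auxiliary constants. Let $\mathcal G_J$ be the set of nonzero functions of the form $b$ or $b-b'$ with $b,b'\in B_J$, and put
$$\Omega_J(t)=\sum_{g\in\mathcal G_J}\big(T(e^t,g)+T(e^t,1/g)\big).$$
For each $J$ one has $\Omega_J=o(s)$. We can therefore choose a nondecreasing integer valued function $J(t)\to\infty$ such that
$$\Omega_{J(t+2)}(t)=o(s(t)).\tag{4.3}$$

**Lemma 4.1.** *One can give each sector $\Sigma_l$ a label $b_l\in\bigcup_JB_J$ and a type, "deficient" or "ramified", with the following properties.*

*(i) One has $b_l\ne b_{l+1}$. Moreover $b_l\in B_{J(t)}$ whenever $t\ge t_0$ and $l\le2L(t)$.*

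*(ii) The deficient sectors labelled $a_j$ have natural density $\delta_j/2$, and the ramified ones have density $\theta_j/2$. The set of all ramified sectors has density $\Theta/2$. The sectors with an auxiliary label are deficient and have density $d_0/2$.*

*(iii) There is a sequence $T_i\to\infty$ with the following property. For $T_i\le t\le2T_i+1$, the only auxiliary labels which occur on the part of the circle $|z|=e^t$ where $h\neq0$ are $c_{0\nu}$ and $c_{1\nu}$, where $\nu\equiv i \pmod 2$.*

*Proof.* Choose $T_i\ge t_0$ inductively with $L(T_{i+1})>4L(2T_i+1)$. Define $\nu(n)\in\{0,1\}$ to be the parity of $i$ when $L(T_i)\le2\pi n\le4L(2T_i+1)$, and to be $0$ for the other integers $n\ge0$. Put
$$J_n=\min\{J(t):\ t\ge t_0,\ L(t)\ge n\},$$
so that $J_n\to\infty$.

Place consecutive half-open intervals $I_1,I_2,\dots$ of lengths $\delta_j+\theta_j$ in $[0,2)$, starting from $0$. Split $I_j$ into a deficient interval of length $\delta_j$ and a ramified interval of length $\theta_j$.

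Let $x_n$ be the fractional part of $n\sqrt2$. To each of the two points $x_n+e$, $e\in\{0,1\}$, we attach a label and a type. If the point lies in $I_j$ with $j\le J_n$, it receives the label $a_j$ and the type of the part of $I_j$ which contains it. Otherwise it receives the label $c_{e\,\nu(n)}$ and the deficient type. The two labels are distinct, because $I_j$ is half-open and has length at most $1$.

We assign these two pairs to $\Sigma_{2n}$ and $\Sigma_{2n+1}$, in an order such that $b_{2n}\ne b_{2n-1}$. This gives (i) and (iii). Statement (ii) follows from the equidistribution of $(x_n)$. For the sets involving infinitely many $j$, one uses that $\bigcup_{j>q}I_j$ is an interval whose length tends to $0$ as $q\to\infty$. ∎

### 4.3 The discrete divisor

Along a line $\Gamma_m$, the function $h$ has Riesz mass approximately $\pi^{-1}H\rho\,dt$. We replace this continuous mass by a discrete one, as in the approximation of subharmonic functions by logarithms of entire functions [19]. Here the points are given large multiplicities.

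Cut $[t_0,\infty)$ into consecutive intervals $I$ with $\int_I\rho L\,dt=1$. For each ramified sector $\Sigma_l$, each $m\in\{l,l+1\}$ and each $I$, consider the integer
$$M=\Big\lfloor\frac1\pi\int_I\chi_0\,A\,\chi(m\pi/L)\,\rho\,dt\Big\rfloor .\tag{4.4}$$
If $M>0$, choose a point $p\in\Gamma_m$ with $\log|p|\in I$ and put $M_p=M$. We call $p$ an *atom* of $\Sigma_l$, with label $b_l$. We choose the atoms to be pairwise distinct and different from the poles of all the $a_j$. Let $\mathfrak D_l=\sum M_p\,[p]$, the sum being over the atoms of $\Sigma_l$.

**Lemma 4.2.** *Let $\Lambda$ be a set of indices $l$ of natural density $d$.*

*(i) The restriction of $h$ to $\bigcup_{l\in\Lambda}\Sigma_l$, extended by zero, has circle means $(d+o(1))s$.*

*(ii) If the sectors $\Sigma_l$, $l\in\Lambda$, are ramified, the divisor $\sum_{l\in\Lambda}\mathfrak D_l$ has counting function $(2d+o(1))s$.*

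*(iii) The set of all atoms, without multiplicities, has counting function $o(s)$.*

*Proof.* Approximating $\chi$ by step functions gives $\sum_{l\in\Lambda}\chi(l\pi/L)=(d+o(1))L/\pi$.

(i) For large $t$ the mean is
$$\frac A{2\pi\rho}\sum_{l\in\Lambda}\int_{l\pi}^{(l+1)\pi}\chi(y/L)\,|\sin y|\,dy=(d+o(1))\frac{AL}{\pi^2\rho}=(d+o(1))\,s .$$

(ii) Each sector has two boundary lines. The integrands in (4.4), including the factor $1/\pi$, therefore add up to
$$(2d+o(1))\,\rho AL/\pi^2=(2d+o(1))\,s''.$$
Each interval $I$ contributes $O(L)$ terms. Taking integer parts thus changes the mass of $\{|z|\le e^t\}$ by $O(\int^t\rho L^2)=o(s')$. The interval containing $t$ carries a mass $O(A)=o(s')$. The mass of the disc is therefore $(2d+o(1))s'$, and one integrates.

(iii) An annulus of logarithmic width $1/\rho$ contains $O(L^2)=o(\rho s)$ atoms. Apply Lemma 2.3 (ii). ∎

Fix a smooth radial probability density $k$ supported in the unit disc, and put $k_\varepsilon(w)=\varepsilon^{-2}k(w/\varepsilon)$. The function $\lambda=\log|\cdot|-k*\log|\cdot|$ is nonpositive and vanishes outside the unit disc. Its Riesz measure is the unit mass at $0$ minus $k$. For a ramified sector we put
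$$v_l(\zeta)=\sum_pM_p\,\lambda\big(\rho_p(\zeta-\zeta_p)/\varepsilon_p\big)\le0,$$
where $p=e^{\zeta_p}$ runs over the atoms of $\Sigma_l$, and $\rho_p,\varepsilon_p$ are the values of $\rho,\varepsilon$ at $p$. On the support of $v_l$, the coordinate $y$ is within $O(\varepsilon)$ of $\{l\pi,(l+1)\pi\}$.

Finally we define the *model weights*
$$u_l=\begin{cases}h-2h\,\mathbf 1_{\Sigma_l}&\text{if }\Sigma_l\text{ is deficient},\\ h+v_l&\text{if }\Sigma_l\text{ is ramified}.\end{cases}$$
If $f=f_1/f_0$ is the function to be constructed, $h$ is the model for $\log|(f_0,f_1)|$, and near $\Sigma_l$ the weight $u_l$ is the model for $\log|f_1-b_lf_0|$.

## 5 The norm attached to the model

The model weights are not subharmonic. In Sect. 5.1 we approximate them by subharmonic functions on small discs. In Sect. 5.2 we combine these functions with the targets to form local norms, and in Sect. 5.3 we estimate the cost of gluing them.

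### 5.1 The local weights

For a point $\zeta_\alpha$ of the half-cylinder $\{t\ge t_0\}$, let $w_\alpha=\rho_\alpha(\zeta-\zeta_\alpha)$ and $D_\alpha(R)=\{w_\alpha\in D(R)\}$. The subscript $\alpha$ on $t,y,\rho,L,\dots$ denotes evaluation at $\zeta_\alpha$.

Choose a maximal family of points for which the discs $D_\alpha(1/3)$ are pairwise disjoint. By (4.1), nearby discs have nearly equal radii. Hence the discs $D_\alpha(1)$ cover $\{t\ge t_0\}$, and the discs $D_\alpha(12)$ form a locally finite family with bounded overlap.

We call $\alpha$ *active* if $t_\alpha\ge t_0+2$ and $L_\alpha\le y_\alpha\le4L_\alpha$. If $\alpha$ is not active, then $h$ and all the $v_l$ vanish on $D_\alpha(4)$. If $\alpha$ is active, let $m=m_\alpha$ be an integer nearest to $y_\alpha/\pi$. By (4.2),
$$|y-m\pi|<\pi/2+1/20\quad\text{on }D_\alpha(4).\tag{5.1}$$
In particular $D_\alpha(4)\subset\Sigma_{m-1}\cup\Sigma_m$.

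**Lemma 5.1.** *Let $\alpha$ be active and $l\in\{m-1,m\}$. There is a subharmonic function $u_{\alpha,l}$ on $D_\alpha(4)$ such that $u_{\alpha,l}=u_l+O(\varepsilon A)$.*

*Proof.* We work in the coordinate $w=w_\alpha$, and write $\varepsilon,A,L$ for the values at $\zeta_\alpha$. By (4.2), the harmonic function
$$\varphi(w)=H_\alpha\,e^{\operatorname{Re}w}\sin(\operatorname{Im}w+y_\alpha-m\pi)$$
equals $h+O(A/L)$ on $\Sigma_m\cap D_\alpha(4)$ and $-h+O(A/L)$ on $\Sigma_{m-1}\cap D_\alpha(4)$. If $\Sigma_l$ is deficient, we take $u_{\alpha,l}=-\varphi$ for $l=m$, and $u_{\alpha,l}=\varphi$ for $l=m-1$.

If $\Sigma_l$ is ramified, we take
$$u_{\alpha,l}=|\varphi|*k_\varepsilon+v_l+C_1\,\varepsilon A\,|w|^2,$$
with a constant $C_1$ to be chosen. Since $|\nabla\varphi|=O(A)$, this is $h+v_l+O(\varepsilon A)$. It remains to check that it is subharmonic.

In the unit neighbourhood of $D(4)$, the Riesz measure of $|\varphi|$ is $\mu=\pi^{-1}H_\alpha e^x\,dx$, carried by the line $w=x+i(m\pi-y_\alpha)$. By (5.1), only atoms on $\Gamma_m$ contribute to $v_l$ on $D(4)$. On this disc we therefore have
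$$\frac1{2\pi}\Delta\big(|\varphi|*k_\varepsilon+v_l\big)\ \ge\ \int k_\varepsilon(w-w')\,d\mu(w')-\sum_pM_p\,k_{\varepsilon'_p}\big(w-w_\alpha(p)\big),\tag{5.2}$$
where $\varepsilon'_p=\varepsilon_p\rho_\alpha/\rho_p=\varepsilon(1+O(L^{-2}))$.

The intervals $I$ of Sect. 4.3 cut the relevant part $|x|\le1$ of the line into $O(L)$ segments of length $O(1/L)$. By (4.2), the integer (4.4) attached to a segment differs from the $\mu$-mass of the segment by $O(A/L^2+1)=O(A/L^2)$. The corresponding atom, if there is one, lies within $O(1/L)$ of every point of the segment.

The kernel $k_\varepsilon$ is $O(\varepsilon^{-2})$, and its derivatives with respect to $w$ and $\varepsilon$ are $O(\varepsilon^{-3})$. The total mass involved is $O(A)$. The right-hand side of (5.2) is thus $O(A\varepsilon^{-3}/L)=O(\varepsilon A)$. Hence $u_{\alpha,l}$ is subharmonic for a large enough constant $C_1$. ∎

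### 5.2 The local norms

To a label $b$ we attach the column vector $e_b=(1,b)^{T}$ and the row vector $\xi_b=(-b,1)$, so that $\xi_be_{b'}=b'-b$.

Let $\alpha$ be active. Let $\Pi_\alpha$ be the monic polynomial in $w_\alpha$ whose divisor is the sum of the polar divisors of $b_{m-1}$ and $b_m$ in $D_\alpha(4)$. On this disc $|\Pi_\alpha|\le1$. We put
$$\Psi_\alpha(z,\xi)=\max\Big(|\Pi_\alpha\,\xi e_{b_m}|\,e^{u_{\alpha,m-1}},\ |\Pi_\alpha\,\xi e_{b_{m-1}}|\,e^{u_{\alpha,m}}\Big).$$
The vectors $\Pi_\alpha e_{b_m}$ and $\Pi_\alpha e_{b_{m-1}}$ are holomorphic, and they are independent outside a discrete set because $b_m\ne b_{m-1}$. Thus $\Psi_\alpha$ is a plurisubharmonic norm over $D_\alpha(4)$. By construction,
$$\Psi_\alpha(z,\xi_{b_l})=|\Pi_\alpha\,(b_m-b_{m-1})|\,e^{u_{\alpha,l}}\qquad(l=m-1,m).\tag{5.3}$$
If $\alpha$ is not active we put $\Psi_\alpha(z,\xi)=|\xi|$ and $\Pi_\alpha=1$.

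The errors are measured, for $t\ge t_0$, by the function
$$\kappa(z)=1+\varepsilon A\,\mathbf 1_{\{0\le y\le5L\}}+\sum_{g\in\mathcal G_{J(t)}}\big|\log|g(z)|\big| .$$
The mean of the second term is $O(\varepsilon AL/\rho)=O(\varepsilon s)$, and that of the third is at most $\Omega_{J(t)}(t)$. By (4.3),
$$\langle\kappa\rangle=o(s).\tag{5.4}$$

**Lemma 5.2.** *Assume that $\alpha$ or $\beta$ is active. At every point of $D_\alpha(4)\cap D_\beta(4)$ where $\kappa$ is finite, one has*
$$\Psi_\alpha\le e^{C\kappa}\,|\Pi_\beta|^{-1}\,\Psi_\beta .$$

*Proof.* If both indices are active and $m_\alpha=m_\beta$, this follows directly from Lemma 5.1.

In the other cases all the $v_l$ vanish at the point $z$ under consideration. Indeed, either one index is not active, or (5.1) shows that $y$ is at distance greater than $1$ from $\pi\mathbb Z$. Let $\Sigma_l$ be the sector containing $z$, put $b=b_l$, and consider the norm
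$$\Psi^0(\xi)=\max\big(|\xi e_b|\,e^{h},\ |\xi|\,e^{u_l}\big).$$
It suffices to show that $\Psi_\alpha/|\Pi_\alpha|$ and $\Psi_\beta/|\Pi_\beta|$ both lie between $e^{-C\kappa}\Psi^0$ and $e^{C\kappa}\Psi^0$. All labels involved belong to $B_{J(t)}$, by Lemma 4.1 (i).

For an index which is not active this is clear, since then $h=u_l=0$ at $z$. Suppose that $\alpha$ is active. Let $\Sigma_{l'}$ be the second sector adjacent to $\Gamma_{m_\alpha}$, and let $b'$ be its label. Whatever the type of $\Sigma_{l'}$, one has $u_{l'}(z)=h(z)$. By Lemma 5.1, $\Psi_\alpha/|\Pi_\alpha|$ is within a factor $e^{O(\varepsilon A)}$ of
$$\max\big(|\xi e_b|\,e^h,\ |\xi e_{b'}|\,e^{u_l}\big).$$
The comparison with $\Psi^0$ now follows from $u_l\le h$ and from the inequalities
$$|\xi e_{b'}|\le(1+|b'|)\,|\xi|,\qquad|\xi|\le\frac{2+|b|+|b'|}{|b-b'|}\,\max\big(|\xi e_b|,|\xi e_{b'}|\big).\qquad∎$$

### 5.3 The cost of the gluing

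For a label $b$, let $h_b$ be the function equal to $h$ on the deficient sectors labelled $b$, and to $0$ elsewhere.

**Proposition 5.3.** *There exist a plurisubharmonic norm $\Psi$ over $\mathbb C$, which is a norm at $z=0$, and a subharmonic function $\psi$ with $\langle\psi\rangle=o(s)$, such that the following hold.*

*(i) For almost every $z$ with $t\ge t_0$, for all $\xi$ and all $b\in B_{J(t)}$,*
$$\log\Psi(z,\xi)\le\log|\xi|+h+\psi+C\kappa,\qquad\log\Psi(z,\xi_b)\le h-2h_b+\psi+C\kappa .$$

*(ii) Near an atom $p$ with label $b$, one has $\Psi(z,\xi)\le C_p|\xi|$ and $\Psi(z,\xi_b)\le C_p|z-p|^{M_p}$ for some constant $C_p$.*

*Proof.* We apply Lemma 3.3 with $X_\alpha=\overline{D_\alpha(1)}$ and $U_\alpha=D_\alpha(R_\alpha)$, where $R_\alpha\in[2,3]$ is chosen below. We take $\gamma_\alpha=\gamma(w_\alpha)$, extended by $1$, for a fixed smooth $\gamma$ with values in $[0,1]$, equal to $0$ on $D(1)$ and to $1$ outside $D(2)$.

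To cover the centre we add the sets $X_0=\{|z|\le e^{t_0}\}$ and $U_0=\{|z|<e^{t_0+1}\}$, with $\Psi_0=|\xi|$ and $K_0=0$. The closure of $U_0$ meets no active disc.

Call $\beta$ a neighbour of $\alpha$ if $X_\beta$ meets the closure of $D_\alpha(3)$. Each $\alpha$ has boundedly many neighbours, itself included. If none of them is active, we take $R_\alpha=3$ and $K_\alpha=0$.

Otherwise we choose $R_\alpha$ by Lemma 3.4, applied in the coordinate $w_\alpha$ to the functions of $\mathcal G_{J(t_\alpha+1)}$ and to the polynomials $\Pi_\beta$ of the neighbours. The zeros of these polynomials are poles of labels in $D_\alpha(12)$. By Lemma 5.2, condition (3.3) then holds with
$$K_\alpha=C\Big(1+\varepsilon_\alpha A_\alpha+\sum_{g\in\mathcal G_{J(t_\alpha+1)}}\Big(\rho_\alpha^2\int_{D_\alpha(12)}\big|\log|g|\big|\,dt\,d\vartheta+\nu_\alpha(g)\Big)\Big),\tag{5.5}$$
where $\nu_\alpha(g)$ is the number of zeros and poles of $g$ in $D_\alpha(12)$.

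We sum (5.5) over the indices with $t\le t_\alpha\le t+1/\rho(t)$. The three contributions are estimated as follows.

– Only $O(L)$ of these indices have $K_\alpha\ne0$. The terms $1+\varepsilon_\alpha A_\alpha$ thus contribute $O(\varepsilon AL)=O(\varepsilon\rho s)$.

– The discs $D_\alpha(12)$ have bounded overlap and lie in the annulus $t-1/\rho\le\log|z|\le t+2/\rho$. The integrals thus contribute $O(\rho)$ times the supremum of $\Omega_{J(\tau+2)}(\tau)$ for $|\tau-t|\le3/\rho$.

– The number of zeros and poles of $g$ in $|z|\le e^{t+2/\rho}$ is at most $\rho\,(T(r,g)+T(r,1/g))$ with $r=e^{t+3/\rho}$. The terms $\nu_\alpha(g)$ thus obey the same bound as the integrals.

By (4.3) and Lemma 2.3 (i), the total is $o(\rho s)$.

The mass of $|\Delta\gamma_\alpha|$ is the same for all the discs. The function $\psi$ of Lemma 3.3 is harmonic near $0$, and we normalize it by $\psi(0)=0$. Lemma 2.3 (ii) and Jensen's formula give $\langle\psi\rangle=o(s)$. The glued norm equals $|\xi|$ at $z=0$, and satisfies
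$$\Psi(z,\cdot)\le e^{\psi(z)}\max_{\alpha:\ z\in U_\alpha}\Psi_\alpha(z,\cdot).$$

(i) The first inequality follows from Lemma 5.1 and $u_l\le h$. It implies the second at the points where $h_b=0$. If $h_b(z)\ne0$, then $z$ lies in a deficient sector $\Sigma_l$ labelled $b$. Every $U_\alpha$ containing $z$ is then active, with $l\in\{m_\alpha-1,m_\alpha\}$. The second inequality follows from (5.3), since $u_l(z)=-h(z)$.

(ii) The functions $\Psi_\alpha/|\xi|$ and $\psi$ are locally bounded above. Let $p$ be an atom of $\Sigma_l$. Every $U_\alpha$ whose closure contains $p$ is active, and (5.1) gives $l\in\{m_\alpha-1,m_\alpha\}$. Near $p$ one has $v_l\le M_p\log|z-p|+O(1)$, and (5.3) gives the claim. ∎

## 6 The meromorphic function

We now lift $\Psi$ to an entire matrix and determine its growth (Sect. 6.1). From this matrix we extract $f$ and obtain lower bounds for its indices (Sect. 6.2). In Sect. 6.3 we show that these bounds are equalities.

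### 6.1 The growth of the matrix

Let $F$ and $E$ be given by Lemma 3.2. We use (3.2) with $\xi'=\xi_b$ and $\xi''=(1,0)$, for which $|\det(\xi',\xi'')|=1$.

Near an atom $p$ with label $b$, Proposition 5.3 (ii) shows that $\|F\|\,|z-p|^{-M_p}$ and $|\xi_bF|\,|z-p|^{-2M_p}$ are bounded by a multiple of $E$, hence square integrable. Since $b$ is holomorphic at $p$, the matrix $F$ vanishes at $p$ to order at least $M_p$, and $\xi_bF$ to order at least $2M_p$.

Let $P$ be an entire function with $P(0)=1$ whose divisor is the sum of all the $\mathfrak D_l$. Then $G=F/P$ is an entire matrix with $G(0)=I$, and
$$\operatorname{ord}_p(\xi_bG)\ge M_p\quad\text{at every atom }p\text{ with label }b.\tag{6.1}$$
Let $Q$ be a greatest common divisor of the entries of $G$, normalized by $Q(0)=1$, and let $N_Q$ be the counting function of its zeros.

Since $E$ is only controlled in $L^2$, we average over thin annuli. We put
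$$[v](t)=\rho(t)^2\int_t^{t+\rho(t)^{-2}}\langle v\rangle(\tau)\,d\tau .$$
By Lemma 2.3 (i), $s(\tau)\sim s(t)$ on the interval of integration.

**Proposition 6.1.** *(i) One has $\langle\log\|G\|\rangle\sim s$ and $N_Q=o(s)$.*

*(ii) For every label $b$ one has $[\log|\xi_bG|]\le s-2[h_b]+o(s)$.*

*Proof.* Let $h^{\rm ram}$ be the function equal to $h$ on the ramified sectors and to $0$ elsewhere. Let $\beta(z)$ be the label of the sector containing $z$ if $h(z)\ne0$, and put $\beta(z)=c_{00}$ otherwise. Then $h_{\beta(z)}(z)=h(z)-h^{\rm ram}(z)$.

Apply (3.2) with $\xi'=\xi_{\beta(z)}$ and $\xi''=(1,0)$. By Proposition 5.3 (i),
$$\log|\xi F|\le\log\Psi(z,\xi)+2h^{\rm ram}+2\psi+C\kappa+\log^+E .$$
A second application of Proposition 5.3 (i) gives, almost everywhere for $t\ge t_0$ and for all $b\in B_{J(t)}$,
$$\log\|G\|\le h+\mathcal E,\qquad\log|\xi_bG|\le h-2h_b+\mathcal E,\tag{6.2}$$
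where
$$\mathcal E=2h^{\rm ram}-\log|P|+3\psi+C\kappa+\log^+E .$$

We claim that $[\mathcal E]=o(s)$. By Lemmas 4.1 and 4.2, both $2\langle h^{\rm ram}\rangle$ and $\langle\log|P|\rangle$ equal $(\Theta+o(1))s$. The means of $\psi$ and $\kappa$ are $o(s)$. Finally $[E^2]=O(\rho^2e^{2t})$, so that concavity of the logarithm gives
$$[\log^+E]\le\tfrac12\log\big(1+[E^2]\big)=O(t+\log\rho)=o(s).$$
This proves the claim. Since $\langle h\rangle\sim s$, (6.2) yields (ii), as well as
$$[\log\|G\|]\le s+o(s).\tag{6.3}$$

To obtain the reverse inequality we use the determinant. Up to sign, $\det G$ is the determinant of the rows $\xi_bG$ and $(1,0)G$, for any $b$. Taking $b=\beta(z)$ in (6.2) gives
$$\log|\det G|\le\log\|G\|+2h^{\rm ram}-h+\mathcal E .$$
Hence
$$[\log|\det G|]\le[\log\|G\|]+(\Theta-1)s+o(s).\tag{6.4}$$

The same description of $\det G$, together with (6.1), shows that $\det G$ is divisible by $PQ$. Since $\det G(0)=1$, Jensen's formula gives
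$$[\log|\det G|]\ge\Theta s+N_Q+o(s).\tag{6.5}$$
Combining (6.3), (6.4) and (6.5), we obtain $N_Q=o(s)$ and $[\log\|G\|]\sim s$.

The function $\langle\log\|G\|\rangle$ is nondecreasing, and $t+\rho(t)^{-2}$ takes all large values. It follows that $\langle\log\|G\|\rangle\sim s$. ∎

### 6.2 The characteristic and the lower bounds

**Lemma 6.2.** *For almost every unit column vector $v\in\mathbb C^2$, the entire vector $Gv/Q$ has no zeros and $\langle\log|Gv|\rangle\sim s$.*

*Proof.* The matrix $G/Q$ vanishes nowhere and is singular only on a discrete set. The first condition therefore excludes countably many complex lines.

For large $n$ define $t_n$ by $s(t_n)=n^3$, and put
$$Y_n(v)=\big\langle\log\|G\|-\log|Gv|\big\rangle(t_n)\ge0 .$$
For every nonzero matrix $B$, the mean of $\log(\|B\|/|Bv|)$ over the unit sphere is at most the mean of $\log(1/|v_1|)$, which is finite. The means of the $Y_n$ are thus bounded, and $\sum n^{-2}Y_n(v)<\infty$ for almost every $v$.

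For such $v$ one has $Y_n(v)=o(s(t_n))$. The assertion follows from Proposition 6.1 (i), since $\langle\log|Gv|\rangle$ is nondecreasing and $s(t_{n+1})\sim s(t_n)$. ∎

We fix such a vector $v$, write $Gv=(g_0,g_1)^T$, and define
$$f=g_1/g_0 .$$

**Proposition 6.3.** *(i) One has $T(r,f)\sim S(r)$.*

*(ii) For every label $b$ one has $\delta(e^t,b)\ge2[h_b](t)/s(t)-o(1)$. In particular $\delta(r,a_j)\ge\delta_j-o(1)$.*

*(iii) For every $j$ one has $\theta(r,a_j)\ge\theta_j-o(1)$.*

*Proof.* (i) The pair $(g_0/Q,g_1/Q)$ is a reduced representation of a holomorphic map $\mathbb C\to\mathbb P^1$. Its characteristic is
$$\langle\log|Gv|\rangle-N_Q+O(1)\sim s .$$
In particular $f$ is a nonconstant meromorphic function, and all labels are small with respect to $f$.

(ii) The function $\phi=g_1-bg_0=(f-b)g_0$ is not identically zero. Its zeros include those of $f-b$, and its poles are among those of $b$, multiplicities included. Moreover $|\phi|\le|\xi_bG|$. Jensen's formula, the monotonicity of counting functions and Proposition 6.1 (ii) give
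$$N(e^t,b,f)\le[\log|\phi|](t)+o(s)\le s-2[h_b]+o(s).$$
For $b=a_j$ one has $2[h_b]=(\delta_j+o(1))s$, by Lemmas 4.1 and 4.2.

(iii) Let $p$ be an atom with label $a_j$. By (6.1), the function $(g_1-a_jg_0)/Q$ vanishes at $p$ to order at least $M_p-\operatorname{ord}_pQ$. If this number is positive, then $g_0/Q$ does not vanish at $p$, because the representation is reduced and $a_j(p)$ is finite. In that case $f-a_j$ has a zero of at least this order.

Therefore $N(r,a_j,f)-\bar N(r,a_j,f)$ is at least the counting function of
$$\sum_p\big(M_p-\operatorname{ord}_pQ-1\big)\,[p],$$
where $p$ runs over the atoms labelled $a_j$. By Lemma 4.2 (ii), (iii) and Proposition 6.1 (i), this counting function equals $(\theta_j+o(1))s$. ∎

### 6.3 The exact values of the indices

*Proof of Theorem 2.4.* Statement (i) is Proposition 6.3 (i).

Let $a$ be a small target different from all the $a_j$. Such targets exist, for instance $a=\infty$. Choose $\nu\in\{0,1\}$ such that $a\notin\{c_{0\nu},c_{1\nu}\}$. Let $\mathcal R$ be the set of radii $r=e^t$ with $T_i\le t\le2T_i$ for some $i\equiv\nu\pmod2$. Each of these disjoint intervals has measure $\log2$ for $d\log\log r$, so $\mathcal R$ has infinite measure.

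By Lemma 4.1 (ii), (iii) and Lemma 4.2 (i), one has $2[h_{c_{0\nu}}+h_{c_{1\nu}}]=(d_0+o(1))s$ on $\mathcal R$. Proposition 6.3 and the first main theorem thus give, as $r\to\infty$ in $\mathcal R$,
$$\begin{gathered}\delta(r,a_j)\ge\delta_j-o(1),\qquad\theta(r,a_j)\ge\theta_j-o(1),\\ \delta(r,c_{0\nu})+\delta(r,c_{1\nu})\ge d_0-o(1),\\ \delta(r,a)\ge-o(1),\qquad\theta(r,a)\ge0 .\end{gathered}\tag{6.6}$$

Let $\eta>0$, and choose $q$ so large that $\sum_{j>q}(\delta_j+\theta_j)\le\eta$. The right-hand sides of (6.6), taken for $j\le q$, add up to at least $2-\eta-o(1)$.

Apply Theorem 2.1 to the distinct small targets $a_1,\dots,a_q,c_{0\nu},c_{1\nu},a$. Its exceptional set has finite measure for $d\log\log r$. There is therefore a sequence of radii in $\mathcal R$, tending to infinity, along which the left-hand sides of (6.6) add up to at most $2+\eta$.

Along this sequence, no left-hand side exceeds its lower bound by more than $2\eta+o(1)$. Hence, for $j\le q$,
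$$\delta(a_j,f)\le\delta_j+2\eta,\qquad\theta(a_j,f)\le\theta_j+2\eta,\qquad\delta(a,f)\le2\eta,\qquad\theta(a,f)\le2\eta .$$
Let $\eta\to0$ and $q\to\infty$. The lower bounds of Proposition 6.3 hold for all large $r$, so we obtain (ii) and (iii). ∎

**Remark 6.4.** The upper bounds for the two indices hold along the same sequence of radii. The function $f$ therefore also satisfies
$$\liminf_{r\to\infty}\Big(1-\frac{\bar N(r,a_j,f)}{T(r,f)}\Big)=\delta_j+\theta_j,$$
and this lower limit is zero for every other small target.

**Remark 6.5.** The hypothesis $\rho\to\infty$ is what allows the number of sectors on a circle to tend to infinity. By Weitsman's theorem [17] it cannot be dropped from Theorem 2.4, even for constant targets. We do not address the inverse problem in finite order, where further restrictions appear.
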